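# Hamming graphs characterize reflexive asymptotic-$c_0$ spaces, and coarse embeddability does not imply uniform embeddability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hamming graphs equi-coarsely embed into every infinite-dimensional Banach space that is not asymptotic-$c_0$. Hence a reflexive, or quasi-reflexive, space is asymptotic-$c_0$ if and only if it does not equi-coarsely contain them. This answers questions of Baudier, Lancien, Motakis and Schlumprecht. Hilbert space cannot replace the Hamming graphs in this statement. We also construct separable reflexive spaces $X$ and $Y$ such that $X$ embeds into $Y$ coarsely but not uniformly.

## 1. Introduction

Banach spaces are real. A map $f$ between metric spaces is a *coarse embedding* if
$$\rho(d(x,y))\le d(f(x),f(y))\le\omega(d(x,y))$$
for nondecreasing $\rho,\omega:[0,\infty)\to[0,\infty)$ with $\rho(t)\to\infty$. A family embeds *equi-coarsely* if the same $\rho,\omega$ work for all its members. A *uniform embedding* is a uniformly continuous injection with uniformly continuous inverse.

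Let $\mathcal F$ be the set of finite subsets of $\mathbb N$ with the metric $|A\triangle B|$. Write elements of $[\mathbb N]^k$ as $\bar m=(m_1<\dots<m_k)$. The *Hamming graph* $H_k$ is $[\mathbb N]^k$ with $d_H(\bar m,\bar n)=|\{i:m_i\ne n_i\}|$. The *Johnson graph* $J_k$ is $[\mathbb N]^k$ with the metric $\frac12|\bar m\triangle\bar n|$.

A normalized basis $(e_i)_{i\le k}$ belongs to the asymptotic structure $\{X\}_k$ if, for every $\varepsilon>0$,
$$\forall X_1\ \exists x_1\in S_{X_1}\ \cdots\ \forall X_k\ \exists x_k\in S_{X_k}:\quad (x_i)\text{ is }(1+\varepsilon)\text{-equivalent to }(e_i),$$
where the $X_i$ range over closed finite-codimensional subspaces. An infinite-dimensional space $X$ is *asymptotic-$c_0$* if all these bases, for all $k$, are uniformly equivalent to the bases of $\ell_\infty^k$. Tsirelson's original space $T^*$ is a reflexive example.

### Previous results

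Baudier, Lancien and Schlumprecht [BLS] proved that $(H_k)$ does not equi-coarsely embed into $T^*$. They also coarsely embedded $\mathcal F$ into every space with a normalized weakly null sequence whose spreading model is not $c_0$. Baudier, Lancien, Motakis and Schlumprecht [BLMS1] extended the non-embedding result to all quasi-reflexive asymptotic-$c_0$ spaces.

The main theorem of [BLMS2] is a partial converse. A separable reflexive space is not asymptotic-$c_0$ if and only if it equi-bi-Lipschitzly contains the "Hamming-type" metrics generated by *some* normalized 1-suppression unconditional basis not equivalent to that of $c_0$. This uses uncountably many test sequences, and no countable subfamily suffices for bi-Lipschitz embeddings [BLMS2, Proposition 3.10].

The authors of [BLMS2] ask whether equi-coarse embeddability of the Hamming graphs alone could be used instead. They propose $T^*(T^*)$ as a possible counterexample (Problem 5.1). They also ask whether some Banach space, in particular $(\bigoplus_n\ell_p^n(T^*))_{T^*}$, contains the Hamming graphs but not the Johnson graphs (Problem 4.4). Fovelle [F] later showed that an interlaced concentration inequality on the Hamming graphs forces a space to be asymptotic-$c_0$. Failure of concentration does not by itself provide embeddings.

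### New results

**Theorem 1.** *If an infinite-dimensional Banach space $X$ is not asymptotic-$c_0$, there is a Lipschitz coarse embedding of $\mathcal F$ into $X$. Consequently, for an infinite-dimensional reflexive or quasi-reflexive space $X$, separable or not, the following are equivalent:*

1. *$X$ is not asymptotic-$c_0$;*
2. *$\mathcal F$ coarsely embeds into $X$;*
3. *the Johnson graphs equi-coarsely embed into $X$;*
4. *the Hamming graphs equi-coarsely embed into $X$.*

Thus one test sequence, or even one test space, suffices. The equivalence needs some hypothesis on $X$, since $c_0$ bi-Lipschitzly contains every separable metric space [A].

The space $T^*(T^*)$ is not asymptotic-$c_0$ [BLMS2, Theorem C], so Problem 5.1 has a negative answer. Problem 4.4 has a negative answer among quasi-reflexive spaces, including the proposed example.

The next result shows that $\mathcal F$ cannot be replaced by $\ell_2$.

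**Theorem 2.** *Hilbert space does not coarsely embed into $T^*(T^*)$.*

We will also see that the rescaled graphs $([\mathbb N]^k,d_H/k)$ do not embed equi-uniformly into $T^*(T^*)$. This difference between large and small scales can be realized by Banach spaces.

**Theorem 3.** *Let $X=(\bigoplus_n\ell_1^n(T^*))_{T^*}$. There is a reflexive space $Y$ with a 1-unconditional basis such that $X$ coarsely embeds into $Y$, but the unit ball of $X$ does not uniformly embed into $Y$.*

Whether coarse and uniform embeddability of Banach spaces are equivalent is a well-known problem (see [B]). Both implications are listed as open in the 2026 paper [D]. They are equivalent for Hilbert targets [Ra]. Uniform embeddability implies coarse embeddability when the target contains its square [Ro]. Kalton [K2] separated coarse from uniform *homeomorphism*, and Naor [N] found a Lipschitz map on a net that is not close to any uniformly continuous map. Theorem 3 disproves the implication from coarse to uniform embeddability. We do not address the reverse implication.

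## 2. Proof of Theorem 1

The map $\bar m\mapsto\{km_i+i:i\le k\}$ embeds $H_k$ isometrically into $J_k$, so (2)⇒(3)⇒(4). The implication (4)⇒(1) is the result of [BLMS1] quoted above. It remains to prove the first assertion. Since $\mathcal F$ is isometric to a subset of $\ell_1$, assume that $X$ does not contain $\ell_1$.

### 2.1. Choosing an array

We first reduce to separable $X$, following [BLMS1, Proposition 3.3]. If $0$ lies in the weak closure of a bounded set $S\subset X$, then $S$ contains a weakly null sequence. Indeed, Kaplansky's theorem reduces this to countable $S$. In a separable space not containing $\ell_1$, bounded sets are weakly sequentially dense in their weak closures [Rt].

Apply this repeatedly to the sets of possible replies $x_i$ in the definition of $\{X\}_k$. For every member of $\{X\}_k$ and every $\varepsilon>0$, we obtain a countably branching normalized weakly null tree whose branches are $(1+\varepsilon)$-equivalent to that member. By [BLMS1, Lemma 3.4], countably many suitable trees span a separable subspace that is not asymptotic-$c_0$. So assume $X$ is separable.

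We use the following theorem [FOSZ, Theorem 4.6]. *A separable space that does not contain $\ell_1$ and is not asymptotic-$c_0$ contains a normalized array $(x_p^i)_{i,p\in\mathbb N}$, with weakly null rows $(x^i_p)_p$, whose asymptotic model $(e_i)$ is not equivalent to the basis of $c_0$.* Here
$$\Big\|\sum_{i\le r}a_ie_i\Big\|=\lim_{p_1<\dots<p_r,\ p_1\to\infty}\Big\|\sum_{i\le r}a_ix^i_{p_i}\Big\|.$$
Such a model is 1-suppression unconditional [BLMS1, Section 3], so $\sup_r\|\sum_{i\le r}e_i\|=\infty$.

A *word* is a finite sequence $\iota=(i_1,\dots,i_r)$ of row numbers. For $P=(p_1<\dots<p_r)$ put $x_{\iota,P}=\sum_lx^{i_l}_{p_l}$. A *subarray* is obtained by taking the same subsequence in every row. By Ramsey's theorem and diagonalization, we may assume that
$$\nu(\iota)=\lim_{\min P\to\infty}\|x_{\iota,P}\|$$
exists for every word. Then $\sup_\iota\nu(\iota)=\infty$.

The following lemma is an array version of Odell's Schreier unconditionality argument [O].

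**Lemma 4.** *After passing to a subarray, for each word $\iota=(i_1,\dots,i_r)$ there is $n_\iota$ with the following property. Let $v=\sum_pa_px_p^{i(p)}$ be a finite sum with $|a_p|\le1$ and $i(p)\le p$. Suppose that $n_\iota\le p_1<\dots<p_r$, and that $i(p_l)=i_l$ and $a_{p_l}=\lambda>0$ for all $l$. Then*
$$2\|v\|\ge\lambda\nu(\iota)-2.$$

*Proof.* Choose $x^*_{\iota,P}\in B_{X^*}$ norming $x_{\iota,P}$. The dual ball is weak\* compact and metrizable. By Ramsey's theorem and diagonalization, assume that $x^*_{\iota,P}\to x^*_\iota$ weak\* as $\min P\to\infty$, for every $\iota$. Put $y^*_{\iota,P}=x^*_{\iota,P}-x^*_\iota$, so that $\|y^*_{\iota,P}\|\le2$.

Fix a word $\iota$ of length $r$, a row $i$, a number $\eta>0$, a set $P_0$ with $|P_0|\le r$, and an infinite set $M$ lying beyond $P_0$. We claim that some infinite $M'\subset M$ satisfies
$$|y^*_{\iota,P_0\cup P_1}(x^i_p)|\le\eta\quad\text{whenever }p\in M',\ P_1\subset M'\cap(p,\infty),\ |P_0|+|P_1|=r.$$
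Otherwise, Ramsey's theorem gives an infinite $M'$ on which this inequality always fails. Let $y^*$ be a weak\* cluster point of $y^*_{\iota,P_0\cup P_1}$ as $\min P_1\to\infty$ in $M'$. If $|P_0|=r$, take $y^*=y^*_{\iota,P_0}$. Then $|y^*(x^i_p)|\ge\eta$ for all $p\in M'$, contradicting weak nullity.

Enumerate the words. Construct infinite sets $M_1\supset M_2\supset\cdots$ with strictly increasing minima. At step $n$, apply the claim with $\eta=4^{-n}$ to the first $n$ words, all $i\le n$, and all eligible $P_0\subset\{\min M_1,\dots,\min M_{n-1}\}$. Pass to the subarray indexed by the minima and relabel. If $\iota$ is the $q$-th word, then
$$|y^*_{\iota,P}(x^i_p)|\le4^{-p}\qquad(p\ge q,\ i\le p,\ p\notin P).$$

Choose $n_\iota$ so that $\min P\ge n_\iota$ implies
$$\sum_{i\le p<q}|y^*_{\iota,P}(x^i_p)|\le\tfrac12,\qquad y^*_{\iota,P}(x_{\iota,P})\ge\nu(\iota)-1.$$
This is possible because $y^*_{\iota,P}\to0$ weak\* and the rows are weakly null. For $P=\{p_1,\dots,p_r\}$ we get
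$$y^*_{\iota,P}(v)\ge\lambda(\nu(\iota)-1)-\tfrac12-\tfrac13\ge\lambda\nu(\iota)-2.\qquad\square$$

### 2.2. First case: $\nu$ is unbounded on constant words

This case is close to [BLS]. Choose constant words $\iota_s=(i_s,\dots,i_s)$, of length $r_s$, with $\nu(\iota_s)\ge4^s$. Choose distinct integers $p(s,m)\ge\max(i_s,n_{\iota_s})$ for $s\le m$, and set
$$F(A)=\sum_{m\in A}\sum_{s\le m}2^{-s}x^{i_s}_{p(s,m)}.$$
This map is 1-Lipschitz. If $|A\triangle B|\ge2(r_s+s)$, one of $A\setminus B$ and $B\setminus A$ contains $r_s$ integers $m\ge s$. Lemma 4 gives $2\|F(A)-F(B)\|\ge2^s-2$. Hence $F$ is a coarse embedding.

### 2.3. Second case: $\nu\le C-1$ on constant words

We attach to each scale $2^b$ a bounded map with values in the span of a single row. This map separates all sufficiently distant sets. It varies slowly except when an element is inserted in a certain range of positions, counted from the top of the set. These ranges are disjoint for different $b$.

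Choose words $\iota_s$ with $\nu(\iota_s)\ge s$. Let $(j_b)_{b\ge1}$ be the sequence obtained by writing $\iota_1$ backwards, then $\iota_2$ backwards, and so on.

For $A\in\mathcal F$ put $\operatorname{rk}_A(m)=|A\cap(m,\infty)|$. For nonempty $G\in\mathcal F$ put
$$\mathcal A_{b,G}=\{G\cup H:\ |H|=5\cdot2^b,\ \min H>\max G\}.$$
This subset of $\mathcal F$ has diameter $10\cdot2^b$. Define
$$\alpha_{b,m}(A)=\big(1-2^{-b}|\operatorname{rk}_A(m)-3\cdot2^b|\big)_+,\qquad
\beta_{b,G}(A)=\big(1-2^{-b}\operatorname{dist}(A,\mathcal A_{b,G})\big)_+.$$
Both functions are $2^{-b}$-Lipschitz with values in $[0,1]$. Moreover,
$$\begin{aligned}\alpha_{b,m}(A)\ne0&\ \Rightarrow\ 2^{b+1}<\operatorname{rk}_A(m)<2^{b+2},\\ \beta_{b,G}(A)\ne0&\ \Rightarrow\ \operatorname{rk}_A(\max G)>2^{b+2}.\end{aligned}\tag{1}$$

Let $\Omega$ be the set of triples $\xi=(b,m,G)$ with $b\le m$ and $\emptyset\ne G\subset\{1,\dots,m-1\}$. Put
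$$a_\xi(A)=\mathbf 1_A(m)\,\alpha_{b,m}(A)\,\beta_{b,G}(A).$$
Let $Q_b(A)$ be the set of triples with first entry $b$ and $a_\xi(A)\ne0$.

Suppose $Q_b(A)$ is nonempty, and let $m_0$ be its least second entry. By (1), at most $2^{b+1}$ second entries occur in $Q_b(A)$, and every third entry satisfies $\max G<m_0$. Since $b\le m_0$,
$$|Q_b(A)|\le2^{b+1}2^{m_0-1}\le4^{m_0}.\tag{2}$$

By the assumption on constant words, there is a nondecreasing sequence $L(m)\ge\max(m,j_1,\dots,j_m)$ such that
$$\Big\|\sum_{p\in P}x^{j_b}_p\Big\|\le C\quad\text{whenever }b\le m,\ |P|\le4^m,\ \min P\ge L(m).$$
Only finitely many triples have a given second entry. We can therefore choose an injection $p:\Omega\to\mathbb N$ such that $p(b,m,G)\ge L(m)$, and such that $p(b,m,G)<p(b',m',G')$ whenever $m<m'$.

Write $v_\xi=x^{j_b}_{p(\xi)}$. By (2), the sum of the $v_\xi$ over any subset of $Q_b(A)$ has norm at most $C$. Separating signs and using convexity gives
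$$\Big\|\sum_{\xi\in Q_b(A)}c_\xi v_\xi\Big\|\le2C\max_\xi|c_\xi|.\tag{3}$$
Define
$$F(A)=\sum_{\xi\in\Omega}a_\xi(A)v_\xi.$$
The sum is finite, because $a_\xi(A)\neq0$ requires $m\in A$.

**Upper estimate.** Let $A'=A\cup\{n\}$ with $n\notin A$. By (1), the nonzero terms of $F(A')-F(A)$ with $m=n$ lie in a single $Q_b(A')$. They contribute at most $2C$.

For each $b$, the terms with $m\ne n$ are supported in $Q_b(A)\cup Q_b(A')$, and their coefficients have modulus at most $2^{1-b}$. By (3), they contribute at most $4C\cdot2^{1-b}$. Summing over $b$ gives $\|F(A')-F(A)\|\le10C$. Thus $F$ is $10C$-Lipschitz.

**Lower estimate.** Fix $s$, and write $\iota_s=(j_{b_1},\dots,j_{b_r})$ with $b_1>\dots>b_r$. Suppose that
$$|A\triangle B|\ge12\cdot2^{b_1}+2n_{\iota_s},\qquad |A|\ge|B|.$$
Then $|A|\ge6\cdot2^{b_1}+n_{\iota_s}$. Let $m_l\in A$ have rank $3\cdot2^{b_l}$, and let $G_l$ be $A$ with its $5\cdot2^{b_l}$ largest elements removed. We have
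$$\max(b_1,n_{\iota_s})\le m_1<\dots<m_r.$$
Hence $\xi_l=(b_l,m_l,G_l)$ belongs to $\Omega$, and $n_{\iota_s}\le p(\xi_1)<\dots<p(\xi_r)$.

Since $A\in\mathcal A_{b_l,G_l}$, we have $a_{\xi_l}(A)=1$. Also
$$\operatorname{dist}(B,\mathcal A_{b_l,G_l})\ge|A\triangle B|-10\cdot2^{b_l}\ge2^{b_l},$$
so $a_{\xi_l}(B)=0$. Lemma 4 gives $2\|F(A)-F(B)\|\ge s-2$. This proves Theorem 1. $\square$

## 3. Concentration in iterated Tsirelson sums

### 3.1. Lattices

From now on, a *lattice* is a Banach space with a fixed 1-unconditional basis, not necessarily normalized. We view it as a space of functions on a countable set. We write $E|_I$ for the subspace supported on $I$, and $E(E')$ for the $E$-sum of copies of $E'$.

The $p$-convexification $E^{(p)}$ has norm $\||a|^p\|_E^{1/p}$. Convexification commutes with lattice sums. Both operations, applied to reflexive lattices, give reflexive lattices.

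Put
$$u_N(E)=\sup\Big\{\big\|\max_{l\le N}|a_l|\big\|:\ a_1,\dots,a_N\in B_E\Big\}.$$
It suffices to take disjointly supported $a_l$ in this supremum. Directly from the definition,
$$u_N(E^{(p)})=u_N(E)^{1/p}\le N^{1/p},\qquad u_N\Big(\big(\textstyle\bigoplus_iE_i\big)_E\Big)\le u_N(E)\sup_iu_N(E_i).\tag{4}$$

Write $U=T^*$. A theorem of Casazza and Odell, in the form of [BLMS2, Proposition 4.9], gives a constant $D\ge2$ such that
$$u_N(U|_{(N,\infty)})\le D\quad\text{for every }N.\tag{5}$$

We also need an asymptotic version of $u_N$. Let $\bar u_N(E)$ be the infimum of the constants $C$ for which
$$\exists I_1\,\forall y_1\,\cdots\,\exists I_N\,\forall y_N:\quad\|y_1+\dots+y_N\|\le C,$$
where each $I_l$ is finite, and $y_l\in B_E$ is finitely supported and vanishes on $I_l$. Clearly $\bar u_N(E)\le u_N(E)$.

If $E_0$ is finite-dimensional, then $\bar u_N(U(E_0))\le D$. Indeed, the $y_l$ can be forced into disjoint sets of summands beyond the $N$-th, and (5) applies. In particular, $\bar u_N(U)\le D$.

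### 3.2. Oscillation

We use iterated weak limits, as in Kalton [K1]; compare [BLS, Proposition 4.1]. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Limits in the variables $m_i,n_i$ are taken along $\mathcal U$, and $\lim_{\bar m}$ means $\lim_{m_1}\cdots\lim_{m_k}$.

For a bounded map $f:[\mathbb N]^k\to E$ into a reflexive space, put
$$f_j(m_1,\dots,m_j)=w\text{-}\lim_{m_{j+1}}\cdots\,w\text{-}\lim_{m_k}f(\bar m),\qquad
\operatorname{osc}(f)=\lim_{\bar m}\|f(\bar m)-f_0\|.$$
Oscillation is a seminorm in $f$, and $\operatorname{osc}(Sf)\le\|S\|\operatorname{osc}(f)$ for bounded linear $S$. For every $\varepsilon>0$ there are disjoint $\bar m,\bar n$ with
$$\|f(\bar m)-f(\bar n)\|\le2\operatorname{osc}(f)+\varepsilon.\tag{6}$$
Let $\omega_f(r)=\sup\{\|f(\bar m)-f(\bar n)\|:d_H(\bar m,\bar n)\le r\}$.

**Lemma 5.** *Let $E$ be a reflexive lattice, let $0=j_0<\dots<j_N=k$, and put $d_l=f_{j_l}-f_{j_{l-1}}$. Then*
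$$\operatorname{osc}(f)\le\bar u_N(E)\max_l\lim_{\bar m}\|d_l(\bar m)\|.$$
*In particular, $\operatorname{osc}(f)\le\bar u_N(E)\,\omega_f(\lceil k/N\rceil)$ for $N\le k$.*

*Proof.* Fix $C>\bar u_N(E)$ and $\varepsilon>0$. Consider the set of $\bar m$ at which $\|f-f_0\|$ and all $\|d_l\|$ are within $\varepsilon$ of their limits. It belongs to the product ultrafilter $\mathcal U^{\otimes k}$.

Choose the $N$ groups of coordinates successively, keeping the section of this set in the product ultrafilter of the remaining variables. At each step, the choices with this property form a set in the ultrafilter for that group.

The vector $d_l$ depends only on the first $l$ groups and tends weakly to zero in the $l$-th group. So we can also arrange that it is within $\varepsilon$ of a finitely supported $y_l$ vanishing on any prescribed finite set. Prescribe these sets using the definition of $\bar u_N(E)$, after rescaling. Since $f-f_0=\sum_ld_l$,
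$$\operatorname{osc}(f)-\varepsilon\le N\varepsilon+C\Big(\max_l\lim_{\bar m}\|d_l\|+2\varepsilon\Big).$$
This proves the first assertion.

Each value of $d_l$ is an iterated weak limit of differences $f(\bar m)-f(\bar n)$ in which the tuples differ only in the $l$-th group. Hence $\|d_l\|\le\omega_f(j_l-j_{l-1})$, which gives the second assertion. $\square$

### 3.3. Proof of Theorem 2

Let $k=N^2$ and let $f:[\mathbb N]^k\to U(U)$ be bounded. We claim that
$$\operatorname{osc}(f)\le(D^2+2D)\,\omega_f(N).\tag{7}$$

Index the coordinates of $U(U)$ by $(s,i)$, where $s$ labels the summand. By (4), (5) and Lemma 5, the part with $s,i>N$ contributes at most $D^2\omega_f(N)$. The part with $s>N$ and $i\le N$ has finite-dimensional summands, so it contributes at most $D\omega_f(N)$.

For $s\le N$, let $f^s$ be the $s$-th component of $f$, and put
$$\alpha_s=\max_{j\le k}\lim_{\bar m}\|f^s_j-f^s_{j-1}\|.$$
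Let $j(s)$ attain this maximum. Lemma 5, with $k$ groups, gives $\operatorname{osc}(f^s)\le D\alpha_s$.

Put $J=\{j(s):s\le N\}$. Consider pairs $\bar m,\bar n$ with $n_i=m_i$ for $i\notin J$, and $m_i<n_i<m_{i+1}$ for $i\in J$, where $m_{k+1}=\infty$. They have Hamming distance at most $N$. Take iterated limits over these $k+|J|$ variables, with the largest variable innermost.

Fix $s$ and put $j=j(s)$. Taking weak limits in all variables larger than $m_j$ turns $f^s(\bar m)-f^s(\bar n)$ into
$$(f^s_j-f^s_{j-1})(m_1,\dots,m_j)+v,$$
where $v$ does not depend on $m_j$. The first term is weakly null in $m_j$. By 1-unconditionality, adding $v$ does not decrease its limiting norm. Weak lower semicontinuity of the norm therefore gives
$$\lim\|f^s(\bar m)-f^s(\bar n)\|\ge\alpha_s.$$
This holds for all $s\le N$, so $\|(\alpha_s)_{s\le N}\|_U\le\omega_f(N)$. The first $N$ components of $f$ thus have joint oscillation
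$$\|(\operatorname{osc}f^s)_{s\le N}\|_U\le D\omega_f(N).$$
This proves (7).

Suppose $G:\ell_2\to U(U)$ is a coarse embedding with controls $\rho,\omega$. Put
$$f(\bar m)=G\Big(N^{-1/2}\sum_{i\le N^2}e_{m_i}\Big).$$
Then $\omega_f(N)\le\omega(\sqrt2)$. By (6) and (7), $\rho(\sqrt{2N})\le2(D^2+2D)\omega(\sqrt2)$ for every $N$, a contradiction. $\square$

### 3.4. Collapsing spaces

Call a reflexive space $E$ *collapsing* if $\operatorname{osc}(f^{(k)})\to0$ whenever maps $f^{(k)}:[\mathbb N]^k\to E$ satisfy
$$\|f^{(k)}(\bar m)-f^{(k)}(\bar n)\|\le\omega\big(d_H(\bar m,\bar n)/k\big)$$
for a single nondecreasing finite function $\omega$ with $\omega(0+)=0$. This property is an isomorphic invariant.

**Lemma 6.** *Let $E$ be a reflexive lattice and $C<\infty$. Suppose that, for each $N$, the index set of $E$ is covered by finitely many sets $I_0,\dots,I_r$ such that $u_N(E|_{I_0})\le C$ and $E|_{I_1},\dots,E|_{I_r}$ are collapsing. Then $E$ is collapsing.*

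*Proof.* The oscillation is at most the sum of the oscillations of the coordinate projections onto the $I_j$. Lemma 5 gives $\limsup_k\operatorname{osc}(f^{(k)})\le C\omega(2/N)$ for every $N$. $\square$

Call a reflexive lattice $E$ on a subset of $\mathbb N$ *flat* if $u_N(E|_{(N,\infty)})\le D$ for all $N$. Flatness is preserved by restriction, convexification, and positive weighting of the coordinates. The space $U$ is flat. So is $\ell^n_{2n}$, since $u_N(\ell^n_{2n})\le n^{1/(2n)}\le2$.

A *tower of depth $0$* is a one-dimensional lattice. A *tower of depth $d$* is a sum $(\bigoplus_iE_i)_E$, where $E$ is flat and all $E_i$ are towers of depth $d-1$. A convexification of a tower is a tower of the same depth.

**Lemma 7.** *Every tower is collapsing.*

*Proof.* In depth $0$ all oscillations vanish. The coordinates of a tower of depth $d$ are tuples $(i_1,\dots,i_d)$. By (4), its restriction to $\{i_1,\dots,i_d>N\}$ has $u_N\le D^d$.

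The other coordinates are covered by the sets $\{i_l=c\}$ with $l\le d$ and $c\le N$. On such a set, the sums at level $l$ reduce to positive scalar factors, which can be absorbed into the next level. Each nonzero restriction is therefore a tower of depth $d-1$. Apply induction and Lemma 6. $\square$

In particular, $T^*(T^*)$ is collapsing. By (6), the rescaled Hamming graphs do not embed into it equi-uniformly.

## 4. Proof of Theorem 3

Let $X_n=\ell_1^n(U)$, with index set $\Gamma_n=\{1,\dots,n\}\times\mathbb N$, and let $X=(\bigoplus_nX_n)_U$.

We first map $X$ into a tower $Z$ using bump functions, in the spirit of Aharoni's embedding [A]. Certain probability measures on the coordinates of $Z$ will distinguish distant pairs from close pairs. We then use these measures to renorm convexifications of $Z$.

### 4.1. A map into a tower

Let $\Sigma$ be the set of pairs $\sigma=(h,j)$ with $h\in2^{\mathbb Z}$, $j\in\mathbb Z$ and $|j|\ge2$. Put $h_\sigma=h$ and
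$$\psi_\sigma(\theta)=(1-|\theta/h-j|)_+\qquad(\theta\in\mathbb R).$$
This function is $1/h_\sigma$-Lipschitz with values in $[0,1]$. We need two further facts.

**(T1)** If $\psi_\sigma(\theta)\ne0$, then $h_\sigma<|\theta|$. For each $h$, at most two values of $j$ give a nonzero value at $\theta$. Summing geometric series,
$$\sum_{\psi_\sigma(\theta)\ne0}h_\sigma\le4|\theta|,\qquad\sum_{\psi_\sigma(\theta)\ne0}h_\sigma^{1/2}\le7|\theta|^{1/2}.$$

**(T2)** If $0<\delta\le2|\theta|$, there is $\sigma$ such that $\delta/8<h_\sigma\le\delta/4$, $\psi_\sigma(\theta)\ge\frac12$, and $\psi_\sigma(\theta')=0$ whenever $|\theta-\theta'|\ge\delta$. Take the dyadic $h$ in this range and an integer $j$ nearest to $\theta/h$. Since $|\theta/h|\ge2$, we have $|j|\ge2$.

Identify $\Sigma$ with $\mathbb N$, and let $V$ be the flat lattice with norm $\|b\|_V=\|(h_\sigma b_\sigma)_\sigma\|_U$. Thus
$$\sup_\sigma h_\sigma|b_\sigma|\le\|b\|_V\le\sum_\sigma h_\sigma|b_\sigma|.$$

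Let $\Lambda=\{(n,\tau,\gamma,\sigma):n\in\mathbb N,\ \gamma\in\Gamma_n,\ \tau,\sigma\in\Sigma\}$. For a function $a$ on $\Lambda$, put
$$B_{n,\tau}(a)=\Big(h_\tau^{-1}\big\|\,|a(n,\tau,\cdot,\cdot)|^{2n}\big\|_{X_n(V)}\Big)^{1/(2n)},\qquad
\|a\|_Z=\Big\|\Big(\big\|(B_{n,\tau}(a))_\tau\big\|_V\Big)_n\Big\|_U.$$
Since $X_n(V)^{(2n)}=\ell^n_{2n}(U^{(2n)}(V^{(2n)}))$, the lattice $Z$ is a tower of depth $5$. It is reflexive, so it contains every function for which this expression is finite.

For $x=(x_n)\in X$ define
$$\Phi(x)(n,\tau,\gamma,\sigma)=\psi_\tau(\|x_n\|)\,\psi_\sigma(x_n(\gamma))\in[0,1].$$

**Lemma 8.** $\|\Phi(x)\|_Z\le14\|x\|$.

*Proof.* The number $B_{n,\tau}(\Phi(x))$ vanishes unless $\psi_\tau(\|x_n\|)\ne0$. In that case $h_\tau<\|x_n\|$, and (T1) gives
$$B_{n,\tau}(\Phi(x))\le(4\|x_n\|/h_\tau)^{1/(2n)}\le2(\|x_n\|/h_\tau)^{1/2}.$$
By (T1) again, $\sum_\tau h_\tau B_{n,\tau}(\Phi(x))\le14\|x_n\|$. Take the $U$-norm in $n$. $\square$

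**Lemma 9.** *Let $x,y\in X$ and $R=\|x-y\|>0$. After possibly interchanging $x$ and $y$, we have $\|x\|\ge R/4$, and there is a probability measure $\mu$ on $\Lambda$ such that:*

- *(a) $\Phi(x)\ge\frac14$ and $\Phi(y)=0$ on the support of $\mu$;*
- *(b) $\int|\Phi(v)-\Phi(w)|\,d\mu\le32\|v-w\|/R$ for all $v,w\in X$;*
- *(c) $\int|a|\,d\mu\le32\|a\|_Z/R$ for all $a\in Z$.*

*Proof.* Interchange $x$ and $y$ if necessary so that the coordinatewise product
$$z=|x-y|\,\mathbf 1_{\{|x|\ge|y|\}}$$
has norm at least $R/2$. Since $0\le z\le2|x|$, we have $\|x\|\ge R/4$.

Choose positive norm-one functionals $(\beta_n)\in U^*$ and $z_n^*\in X_n^*$ with
$$\sum_n\beta_n\|z_n\|=\|z\|,\qquad\sum_\gamma z_n^*(\gamma)z_n(\gamma)=\|z_n\|.$$
When $z_n\ne0$, obtain $\tau_n$ from (T2) with $\theta=\|x_n\|$ and $\delta=\|z_n\|$. When $z_n(\gamma)>0$, obtain $\sigma_{n,\gamma}$ from (T2) with $\theta=x_n(\gamma)$ and $\delta=z_n(\gamma)$. For these pairs put
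$$\lambda_{n,\gamma}=(n,\tau_n,\gamma,\sigma_{n,\gamma}),\qquad
\mu(\{\lambda_{n,\gamma}\})=\frac{\beta_nz_n^*(\gamma)z_n(\gamma)}{\|z\|}.$$
This is a probability measure, and (a) follows from (T2).

The Lipschitz constants of the bumps give
$$|\Phi(v)-\Phi(w)|(\lambda_{n,\gamma})\le\frac{8\|v_n-w_n\|}{\|z_n\|}+\frac{8|v_n(\gamma)-w_n(\gamma)|}{z_n(\gamma)}.$$
The integral of each term is at most
$$\frac8{\|z\|}\sum_n\beta_n\|v_n-w_n\|\le\frac{16\|v-w\|}R.$$
This proves (b).

For (c), fix $n$ with $z_n\neq0$. The numbers
$$\pi_n(\gamma)=\frac{z_n^*(\gamma)z_n(\gamma)}{\|z_n\|}\le2z_n^*(\gamma)\frac{h_{\sigma_{n,\gamma}}}{h_{\tau_n}}$$
sum to one over the support of $z_n$. By Jensen's inequality,
$$\sum_\gamma\pi_n(\gamma)|a(\lambda_{n,\gamma})|\le\Big(\sum_\gamma\pi_n(\gamma)|a(\lambda_{n,\gamma})|^{2n}\Big)^{1/(2n)}\le2B_{n,\tau_n}(a).$$
Since $\|z_n\|\le8h_{\tau_n}$,
$$\int|a|\,d\mu\le\frac{16}{\|z\|}\sum_n\beta_nh_{\tau_n}B_{n,\tau_n}(a)\le\frac{32}R\|a\|_Z.\qquad\square$$

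### 4.2. The space $Y$

For $s\in\mathbb N$ let $R_s=32\cdot4^{s^2}$. Let $\mathcal M_s$ be the set of measures given by Lemma 9 for pairs at distance at least $R_s$. For integers $t\ge s$, let $Y_{s,t}$ be $Z^{(t)}$ with the norm
$$\|a\|_{s,t}=\max\Big\{\|a\|_{Z^{(t)}},\ 4^s\sup_{\mu\in\mathcal M_s}\|a\|_{L_s(\mu)}\Big\}.$$
For $\mu\in\mathcal M_s$, Lemma 9(c) gives $\|a\|_{L_s(\mu)}\le\|a\|_{L_t(\mu)}\le\|a\|_{Z^{(t)}}$. Hence
$$\|a\|_{Z^{(t)}}\le\|a\|_{s,t}\le4^s\|a\|_{Z^{(t)}}.\tag{8}$$
Applying (4) to the first term of the norm, and $\max_l|a_l|^s\le\sum_l|a_l|^s$ to the second, gives
$$u_N(Y_{s,t})\le N^{1/s}.\tag{9}$$

Define
$$Y_s=\Big(\bigoplus_{t\ge s}Y_{s,t}\Big)_{U|_{[s,\infty)}},\qquad Y=\Big(\bigoplus_{s\ge1}Y_s\Big)_U.$$
The space $Y$ is reflexive and has a 1-unconditional basis.

### 4.3. There is no uniform embedding

By (8), $Y_s$ is isomorphic to $(\bigoplus_{t\ge s}Z^{(t)})_{U|_{[s,\infty)}}$, a tower of depth $6$. Thus each $Y_s$ is collapsing by Lemma 7.

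On the part of $Y$ where $s>N$, we also have $t>N$. By (4), (5) and (9), this part has $u_N\le D^2N^{1/N}\le2D^2$. Lemma 6 shows that $Y$ is collapsing.

Define
$$g_k(\bar m)=\frac1k(e_{m_1},\dots,e_{m_k})\in X_k\subset X.$$
These vectors lie in $B_X$, and
$$\frac{d_H(\bar m,\bar n)}k\le\|g_k(\bar m)-g_k(\bar n)\|\le\frac{2d_H(\bar m,\bar n)}k.$$

Let $G:B_X\to Y$ be uniformly continuous. Its modulus of continuity is finite because $B_X$ is convex. Hence $\operatorname{osc}(G\circ g_k)\to0$. By (6),
$$\inf\{\|G(x)-G(y)\|:\ x,y\in B_X,\ \|x-y\|\ge1\}=0.$$
So $G$ is not a uniform embedding.

### 4.4. The coarse embedding

We use a standard gluing over annuli. For $t\ge1$, let $\chi_t:[0,\infty)\to[0,1]$ equal $1$ on $[4^t,4^{t+1}]$, vanish outside $(4^{t-1},4^{t+2})$, and be affine on the two remaining intervals. Its Lipschitz constant is at most $2\cdot4^{-t}$. Define $F:X\to Y$ by
$$F(x)=\big(2^{-s}\chi_t(\|x\|)\,\Phi(x)\big)_{s\le t}.$$
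For each $x$, only finitely many components are nonzero.

**Upper estimate.** Let $\|v-w\|\le1$. At most six values of $t$ have $\chi_t(\|v\|)\ne0$ or $\chi_t(\|w\|)\ne0$. For these values, $\|v\|,\|w\|\le4^{t+3}$. Since $0\le\Phi\le1$, Lemma 8 gives
$$\|\Phi(v)\|_{Z^{(t)}},\ \|\Phi(w)\|_{Z^{(t)}}\le(14\cdot4^{t+3})^{1/t}\le c:=3584.$$
For $\mu\in\mathcal M_s$, Lemma 9(b) and $|\Phi(v)-\Phi(w)|\le1$ give
$$\|\Phi(v)-\Phi(w)\|_{L_s(\mu)}\le(32/R_s)^{1/s}=4^{-s}.$$
Therefore $\|\Phi(v)-\Phi(w)\|_{s,t}\le2c$. By (8) and $s\le t$,
$$\big|\chi_t(\|v\|)-\chi_t(\|w\|)\big|\,\|\Phi(w)\|_{s,t}\le2\cdot4^{-t}\cdot4^sc\le2c.$$
Summing over the components,
$$\|F(v)-F(w)\|\le6\sum_s2^{-s}\cdot4c=24c.$$
Subdividing segments gives $\|F(x)-F(y)\|\le24c(\|x-y\|+1)$ for all $x,y\in X$.

**Lower estimate.** Let $\|x-y\|\ge R_s$. Order the pair and choose $\mu\in\mathcal M_s$ as in Lemma 9. Since $\|x\|\ge R_s/4\ge4^s$, there is $t\ge s$ with $\chi_t(\|x\|)=1$.

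By Lemma 9(a), the $(s,t)$ component of $F(x)-F(y)$ is at least $2^{-s}/4$ on the support of $\mu$. Hence
$$\|F(x)-F(y)\|\ge4^s\cdot\frac{2^{-s}}4=2^{s-2}.$$
Thus $F$ is a coarse embedding, and Theorem 3 is proved. $\square$

## References

[A] I. Aharoni, *Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$*, Israel J. Math. 19 (1974).

[BLS] F. Baudier, G. Lancien, Th. Schlumprecht, *The coarse geometry of Tsirelson's space and applications*, J. Amer. Math. Soc. 31 (2018); arXiv:1705.06797.

[BLMS1] F. Baudier, G. Lancien, P. Motakis, Th. Schlumprecht, *A new coarsely rigid class of Banach spaces*, J. Inst. Math. Jussieu 20 (2021); arXiv:1806.00702.

[BLMS2] F. Baudier, G. Lancien, P. Motakis, Th. Schlumprecht, *The geometry of Hamming-type metrics and their embeddings into Banach spaces*, arXiv:2004.04805.

[B] B. M. Braga, *Coarse and uniform embeddings*, J. Funct. Anal. 272 (2017); arXiv:1512.03109.

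[D] A. Das, *Coarse embeddability ratios of Banach spaces*, arXiv:2606.30909.

[F] A. Fovelle, *Hamming graphs and concentration properties in non-quasi-reflexive Banach spaces*, arXiv:2106.04297.

[FOSZ] D. Freeman, E. Odell, B. Sarı, B. Zheng, *On spreading sequences and asymptotic structures*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1607.03587.

[K1] N. J. Kalton, *Coarse and uniform embeddings into reflexive spaces*, Q. J. Math. 58 (2007).

[K2] N. J. Kalton, *The uniform structure of Banach spaces*, Math. Ann. 354 (2012).

[N] A. Naor, *Uniform nonextendability from nets*, C. R. Math. Acad. Sci. Paris 353 (2015).

[O] E. Odell, *On Schreier unconditional sequences*, Contemp. Math. 144 (1993).

[Ra] N. L. Randrianarivony, *Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space*, Proc. Amer. Math. Soc. 134 (2006).

[Ro] C. Rosendal, *Separation ratios of maps between Banach spaces*, C. R. Math. 361 (2023); arXiv:2304.03675.

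[Rt] H. P. Rosenthal, *Point-wise compact subsets of the first Baire class*, Amer. J. Math. 99 (1977).
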